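\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\bP}{\bar\Phi}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Wasserstein Two-Sample Tests in High Dimension: Limit Law, Exact Power and the Sample Size Needed for Each Moment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract} We study the empirical quadratic Wasserstein distance between two samples when the sample size $n$ grows as any power of the dimension $p$. After the within-sample scatter is removed, the statistic is asymptotically normal under the null and under alternatives. Its asymptotic variance is explicit and contains the universal constant $\pi^2/3-2$. For distributions that share their first $l-1$ moments, we find the leading effect of the $l$th moments on the mean of the statistic. This gives the exact asymptotic power of a sample-splitting test, which passes from trivial to full power at $n\asymp p^{l-2}/(\log p)^l$. The ordinary Wasserstein permutation test has the same critical exponent $l-2$. In particular, Wasserstein tests detect differences in odd moments at sample sizes where kernel tests with the usual bandwidth are powerless.
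\\
\strut\textbf{Keywords:} High dimensionality; Optimal transport; Power analysis; Random assignment; Two-sample testing.

\section{Introduction}
Many two-sample tests reject when a distance between the empirical distributions is large. Common choices are the maximum mean discrepancy (MMD; Gretton et al., 2012), the energy distance (Sz\'ekely and Rizzo, 2004) and the Wasserstein distance (Ramdas et al., 2017). For the first two, the effect of a large dimension $p$ is well understood (Zhu and Shao, 2021; Gao and Shao, 2023). Yan and Zhang (2023) derived null and non-null central limit theorems (CLTs) for MMD as $p$ and the sample size $n$ diverge together. They found that a difference in the $l$th moments goes unnoticed until $n$ reaches a power of $p$ that grows with $l$, and they closed by asking what happens for the Wasserstein distance. We answer this question when $n$ is polynomial in $p$.

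The Wasserstein statistic is the value of an assignment problem, so it has no kernel to expand. Its limit theory has been developed in fixed dimension. The CLT of del Barrio and Loubes (2019) degenerates under the null; see del Barrio et al.\ (2025) for a survey. Null fluctuations on the flat torus are treated by Feng and Mordant (2026) and Feng (2026). In high dimension, Ghosh et al.\ (2026) study the consistency of tests derived from optimal transport, and Hu and Lin (2026) obtain a null limit for a statistic computed after learning a projection. We know of no earlier limit law or power formula for the Wasserstein distance itself when $p$ grows with $n$.

We work in the multivariate model used by Yan and Zhang and obtain four results. First, the assignment part of the statistic is asymptotically normal at every polynomial order, with asymptotic variance $(\pi^2/3-2)n\tr(\Sigma_1\Sigma_2)/(2\log n)$, where $\Sigma_1,\Sigma_2$ are the covariance matrices (Theorem \ref{th1}). Second, when the first $l-1$ moments agree, the relevant contrast of means is governed by the squared Frobenius distance between the $l$th moment tensors (Theorem \ref{th2}). Third, these facts yield a test with normal critical values and a closed-form asymptotic power (Theorem \ref{th3}). Finally, the permutation $p$-value of the unmodified Wasserstein distance is asymptotically uniform below the order $p^{l-2}$ and tends to zero above it (Theorem \ref{th4}). Table \ref{tb1} sets these orders beside those for MMD.

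\begin{table}[h]
\centering\footnotesize
\caption{Sample size orders for a discrepancy of squared Frobenius norm $\Theta(p)$. The MMD column is from Yan and Zhang (2023), under their conditions.}\label{tb1}
\begin{tabular}{lll}
\\
Lowest-order discrepancy & MMD has trivial power for & Wasserstein power changes at\\
covariance, with equal traces & $n=o(p^{1/2})$ & consistent at every order\\
third moments & $n=o(p^{3/2})$ & $n\asymp p/(\log p)^3$\\
fourth moments & $n=o(p^{3/2})$ & $n\asymp p^2/(\log p)^4$\\
$l$th moments, $l\ge3$ odd & $n=o(p^{l-3/2})$ & $n\asymp p^{l-2}/(\log p)^l$\\
$l$th moments, $l\ge4$ even & $n=o(p^{l-5/2})$ & $n\asymp p^{l-2}/(\log p)^l$
\end{tabular}
\end{table}

The closest limit theorem to ours is the CLT of Mordant (2026) for the assignment problem with independent uniform costs. Our setting differs in three ways. (i) The cost matrix is built from inner products and has rank at most $p$, which may be far below $n$. (ii) The optimum uses entries in the Gaussian tail, which changes the variance; for independent Gaussian entries the first-order behavior was found by Mordant and Segers (2021). (iii) A power analysis needs the mean to a precision finer than the standard deviation, which may be smaller than the mean by any power of $p$. Our starting point is a formula for the Laplace transform of the optimum as a volume. It is an analogue of the formula of Vitale (1991) for random determinants. The same mixed-volume argument appears in Feng et al.\ (2026), and we claim no novelty for it. The main new tool is Lemma \ref{taylor}, a Taylor expansion of any order for the expected maximum of polynomially many nearly orthogonal linear forms.

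Formally, the signal seen by the Wasserstein test is that of the kernel $\exp(\ip xy/h)$ with $h\asymp(p/\log n)^{1/2}$, whereas the usual MMD bandwidth is of order $p$. The smaller bandwidth gives more weight to higher moments. The price is noise from averaging over only $n$ matched pairs.

We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_{\rm F}$ and $\|\cdot\|_{\rm op}$ for the Frobenius and operator norms, $\Phi=1-\bP$ for the standard normal distribution function, and $\gamma$ for Euler's constant. Throughout,
\[
\beta=(2\log n)^{1/2},\qquad \kappa=\pi^2/3-2 .
\]
Limits are taken as $p\to\infty$.

\section{Preliminaries}
Let $X_1,\ldots,X_n$ and $Y_1,\ldots,Y_n$ be independent samples from laws $P$ and $Q$ on $\R^p$, with means $\mu_1,\mu_2$. The hypothesis is $H_0:P=Q$. The squared Wasserstein distance between the empirical distributions is
\[
W_n^2=\min_{\tau}\frac1n\sum_{i=1}^n\|X_i-Y_{\tau(i)}\|^2,
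\]
where $\tau$ ranges over permutations. Its nonlinear part is the assignment value
\[
M_n=\max_\tau\sum_{i=1}^n\ip{X_i-\mu_1}{Y_{\tau(i)}-\mu_2}.
\]
Subtracting the within-sample scatter isolates $M_n$ without knowledge of the means. Put
\[
D(X,Y)=nW_n^2-\sum_i\|X_i-\bar X\|^2-\sum_j\|Y_j-\bar Y\|^2 .
\]
With $\tilde X=\bar X-\mu_1$ and $\tilde Y=\bar Y-\mu_2$, expanding the squares gives
\begin{equation}\label{dec}
D(X,Y)=-2M_n+n\|\mu_1-\mu_2\|^2+2n\ip{\mu_1-\mu_2}{\tilde X-\tilde Y}+n\|\tilde X\|^2+n\|\tilde Y\|^2 .
\end{equation}

\section{Null and non-null central limit theorems}
\subsection{Assumptions}
Below $K$ is an arbitrary fixed constant.
\begin{assumption}\label{a1}
$X_i=\Gamma_1U_i+\mu_1$ and $Y_j=\Gamma_2V_j+\mu_2$, where $\Gamma_1,\Gamma_2\in\R^{p\times q}$ and $q\le Kp$. The vectors $U_i$ and $V_j$ have independent coordinates with mean zero and variance one. For every $r$, the $r$th absolute moments of the coordinates are bounded uniformly.
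\end{assumption}
\begin{assumption}\label{a2}
The matrices $\Sigma_a=\Gamma_a\Gamma_a^\top$ satisfy $\|\Sigma_a\|_{\rm op}\le K$ and $\tr(\Sigma_a\Sigma_b)\ge p/K$ for $a,b\in\{1,2\}$.
\end{assumption}
\begin{assumption}\label{a3}
$p^{1/K}\le n\le p^K$.
\end{assumption}
The coordinates may be discrete and need not be identically distributed, and the covariance matrices may be singular. Set
\[
s^2=\tr(\Sigma_1\Sigma_2),\qquad \sigma_n^2=\frac{\kappa\,n s^2}{2\log n}.
\]

\subsection{The CLT for the assignment value}
One theorem covers the null and the alternatives.
\begin{theorem}\label{th1}
Under Assumptions \ref{a1}--\ref{a3},
\[
\frac{M_n-\E M_n}{\sigma_n}\to N(0,1)\ \text{in distribution},\qquad
\frac{\E M_n}{ns}=\Phi^{-1}\Big(1-\frac1n\Big)+\frac{2\gamma-1+o(1)}{\beta}.
\]
\end{theorem}
A sum of $n$ independent inner products has variance $ns^2$, so optimizing reduces the variance by a factor of order $\log n$.

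\begin{remark}
Suppose that $H_0$ holds and $\var(\|X_1-\mu_1\|^2)\ge p/K$. By Theorem \ref{th1}, the squared norms dominate the fluctuation of $nW_n^2$, which is therefore asymptotically normal with variance $2n\var(\|X_1-\mu_1\|^2)$. These norms are unchanged when the pooled sample is permuted. Thus it is the smaller fluctuation of $M_n$ that matters for testing.
\end{remark}

\subsection{The test statistic}
The expansion of $\E M_n$ is too coarse to center the statistic, so we cancel the mean by sample splitting. Suppose that each sample has $4n$ observations, divided into blocks $X^1,\ldots,X^4$ and $Y^1,\ldots,Y^4$ of size $n$. Define
\begin{gather*}
S_n=D(X^1,Y^1)+D(X^2,Y^2)-D(X^3,X^4)-D(Y^3,Y^4),\\
\hat\sigma_n^2=\frac{\kappa}{8\log n}\sum_{i=1}^n\ip{X^1_i-X^2_i}{Y^1_i-Y^2_i}^2 .
\end{gather*}
The test rejects $H_0$ when $S_n>4\hat\sigma_nz_{1-\alpha}$, where $z_{1-\alpha}=\Phi^{-1}(1-\alpha)$. Let $m(P,Q)=\E M_n$, which is symmetric in $P$ and $Q$. By (\ref{dec}),
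\begin{equation}\label{meanS}
\E S_n=2n\|\mu_1-\mu_2\|^2+2\mathcal C_n,\qquad \mathcal C_n=m(P,P)+m(Q,Q)-2m(P,Q).
\end{equation}

\subsection{The mean under higher-order alternatives}
To evaluate $\mathcal C_n$ we assume the following for a fixed $l\ge3$.
\begin{assumption}\label{a4}
$\Gamma_1=\Gamma_2=\Gamma$, and $\E U_1(k)^r=\E V_1(k)^r$ for all $k$ and all $r<l$. Each coordinate has a density $\exp(-\psi)$, where $\psi$ is $C^{l+1}$ and $|\psi^{(r)}(x)|\le K(1+|x|)^K$ for $1\le r\le l+1$.
\end{assumption}
Bounded variables plus independent Gaussian noise meet the smoothness condition, and they can match any number of moments. Let $\cT_1=\E(X_1-\mu_1)^{\otimes l}$ and $\cT_2=\E(Y_1-\mu_2)^{\otimes l}$. With $\Delta_k=\E V_1(k)^l-\E U_1(k)^l$ and $A=\Gamma^\top\Gamma$,
\begin{equation}\label{tensor}
\|\cT_1-\cT_2\|_{\rm F}^2=\sum_{k,k'}A_{kk'}^l\Delta_k\Delta_{k'}=O(p).
\end{equation}
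\begin{theorem}\label{th2}
Under Assumptions \ref{a1}--\ref{a4} there is $c>0$ such that
\[
\frac{\mathcal C_n}{n}=\{1+o(1)\}\Big(\frac\beta s\Big)^{l-1}\frac{\|\cT_1-\cT_2\|_{\rm F}^2}{l!}+O\big(p^{(3-l)/2-c}\big).
\]
\end{theorem}
The first term dominates when $\|\cT_1-\cT_2\|_{\rm F}^2\asymp p$, as it is for a fixed pair of coordinate laws with $\Delta_k\neq0$ and $\Gamma=I_p$.

\section{Power analysis}
\subsection{What is the exact power?}
\begin{theorem}\label{th3}
Let Assumptions \ref{a1}--\ref{a3} hold.
\begin{enumerate}
\item[(i)] Under $H_0$, $S_n/(4\hat\sigma_n)\to N(0,1)$ in distribution.
\item[(ii)] Suppose that $X_1-\mu_1$ and $Y_1-\mu_2$ have the same law, or that Assumption \ref{a4} holds with $\|\cT_1-\cT_2\|_{\rm F}^2\ge p/K$. Then the power is $\Phi(-z_{1-\alpha}+\lambda_n)+o(1)$, where
\[
\lambda_n=\frac12\Big(\frac n\kappa\Big)^{1/2}\bigg\{\frac\beta s\|\mu_1-\mu_2\|^2+\Big(\frac\beta s\Big)^{l}\frac{\|\cT_1-\cT_2\|_{\rm F}^2}{l!}\bigg\}.
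\]
\item[(iii)] If $\|\Sigma_1-\Sigma_2\|_{\rm F}^2\ge p/K$, the power tends to one.
\end{enumerate}
\end{theorem}
For example, let $\mu_1=\mu_2$, $\Gamma=I_p$ and $\Delta_k=\Delta\ne0$. Then
\[
\lambda_n=\frac{\Delta^2}{2\,l!\,\kappa^{1/2}}\bigg\{\frac{n(2\log n)^l}{p^{l-2}}\bigg\}^{1/2}.
\]
The power tends to $\alpha$ or to one according as the ratio in braces tends to zero or to infinity. For third moments the test is thus consistent throughout $p\le n=o(p^{3/2})$, where MMD has trivial power. For even $l$ the comparison is reversed, in that the trivial range in Table \ref{tb1} ends earlier for MMD. The test is also weak against shifts. It needs $\|\mu_1-\mu_2\|^2$ of order $\{p/(n\log n)\}^{1/2}$, against $p^{1/2}/n$ for MMD.

\subsection{When does the permutation test have power?}
The exponent $l-2$ is not caused by sample splitting. Take two samples of size $n$. Let $\hat\pi_n$ be the permutation $p$-value of $W_n^2$, that is, the fraction of splits of the pooled sample whose value of $W_n^2$ is at least the observed one.
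\begin{theorem}\label{th4}
Let Assumptions \ref{a1}--\ref{a4} hold with $\mu_1=\mu_2$.
\begin{enumerate}
\item[(i)] If $\|\cT_1-\cT_2\|_{\rm F}^2\ge p/K$ and $n(\log n)^l/p^{l-2}\to\infty$, then $\hat\pi_n\to0$ in probability.
\item[(ii)] If $n\le p^{l-2-c_0}$ for some $c_0>0$, then $\hat\pi_n$ converges in distribution to the uniform law on $[0,1]$.
\end{enumerate}
\end{theorem}

\section{Discussion}
Three questions remain. The exact power of the permutation test in the critical window requires a joint limit law for several splits, which we do not prove. We treat covariance differences only when they are of order $p$ in squared Frobenius norm. The volume formula also requires equal block sizes. Finally, the $o(1)$ terms in our theorems come from extreme-value approximations and can be expected to decay slowly, so we make no claim about the finite-sample accuracy of the normal critical value.

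\begin{appendices}
\section{Some useful results}\label{appA}
Fix $\varepsilon>0$ and put $L=p^\varepsilon$, $\delta=Lp^{-1/2}$ and $\eta=p^{-1/6}$. We write $x\lp y$ if $|x|\le L^Cy$ for large $p$. Exponents $C$ and $c>0$ do not depend on $\varepsilon$. Only finitely many occur, and we take $\varepsilon$ so small that each product $L^Cp^{-c}$ decays polynomially. A quantity is \emph{negligible} if it is $O(p^{-b})$ for every $b$. An event is \emph{overwhelming} if its complement has negligible probability. All bounds are uniform in the vectors and weights concerned.

With $a_j=\Gamma_1^\top\Gamma_2V_j/s$ we have $M_n/s=\max_\tau\sum_i\ip{U_i}{a_{\tau(i)}}$. Call an array $a_1,\ldots,a_N\in\R^q$, $N\le2n$, \emph{regular} if
\[
|\ip{a_j}{a_{j'}}-1\{j=j'\}|\le\delta,\qquad |a_{jk}|\le\delta\qquad\text{for all }j,j',k.
\]
Replacing $\delta$ by $2\delta$ affects nothing below. By the moment inequalities of Whittle (1960) for linear and quadratic forms, our random array is regular with overwhelming probability. Given a regular array, put $z=(\ip U{a_j})_j$. By the same inequalities, every moment of $(\|z\|_\infty-L)_+$ is negligible. We may therefore \emph{clip} the entries of $z$ to $[-L,L]$ at negligible cost. Let $Z$ denote a standard Gaussian vector in $\R^N$.

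Theorem \ref{th1} and Lemmas \ref{comp} and \ref{close} hold, with the same proofs, when $U$ and $V$ are mixtures of two laws of the stated type.

\begin{lemma}\label{comp}
Let the array be regular, and let $f:\R^2\to\R$ have derivatives of orders one to three that are $\lp1$. For all $v,v'\in[-\infty,\infty)^N$, each with a finite entry,
\[
\E f\{\max(z+v),\max(z+v')\}-\E f\{\max(Z+v),\max(Z+v')\}\lp\eta .
\]
\end{lemma}
\begin{proof}
This is the standard smoothing argument (Chatterjee, 2006; Chernozhukov et al., 2013). Replace each maximum by $b^{-1}\log\sum_j\exp\{b(z_j+v_j)\}$ with $b=p^{1/6}$, at a cost $\lp1/b$. The arrays of second and third derivatives of the resulting function of $z$ have $\ell^1$ norms $\lp b$ and $\lp b^2$. Replacing the coordinates of $U$ by Gaussians, one at a time, costs $\lp q\delta^3b^2$. Gaussian interpolation between covariance matrices that differ entrywise by at most $\delta$ costs $\lp\delta b$.
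\end{proof}

Now let $z\in\R^n$ be any random vector with entries $O(L)$. Put $\varphi(v)=\E\max(z+v)$ and $u_r=\max(z-r)$. For weights $e\in(0,\infty)^n$, write $|e|=\sum_je_j$ and $w=e/|e|$. Kantorovich duality gives
\begin{equation}\label{G}
G(e):=\min_r\{\ip er+|e|\varphi(-r)\}=|e|\max\{\E z_J:\ J\text{ is a random index with law }w\}.
\end{equation}
A minimizer normalized by $\E u_r=0$ is called a \emph{potential} of $e$. Equivalently, $\E u_r=0$ and some randomized maximizer of $z_j-r_j$ has law $w$. The variable $u_r$ has mean zero and range $O(L)$, and $r_j=z_j-u_r$ with positive probability. Hence $u_r$ and all $r_j$ are $O(L)$. The function $G$ is concave, with $\nabla G=r$ almost everywhere. It extends continuously to $e_j=0$, where it does not involve $z_j$. We write $\E_e$ for expectation over independent standard exponential weights.

\begin{lemma}\label{vol}
Let $H$ be the maximal assignment value of an $n\times n$ matrix whose rows are independent copies of $z$. For $t>0$,
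\[
\E\exp(tH)=\int_{\R_+^n}\exp(-\|e\|_t)\,de,\qquad \|e\|_t=\sup_r\frac{\sum_je_j\exp(-tr_j)}{\E\exp(tu_r)} .
\]
If $tL\le1$, the partial derivatives of $\|e\|_t$ are $\exp\{O(tL)\}$, and
\begin{equation}\label{exp}
\|e\|_t=|e|-tG(e)+t^2R/2+O(|e|t^3L^3).
\end{equation}
Here $R$ lies between the values of $\sum_je_jr_j^2-|e|\E u_r^2$ at a potential of $e$ and at a potential of some $e'$ with $e'_j/e_j=\exp\{O(tL)\}$. In particular, $\E H=\E_eG(e)$.
\end{lemma}
\begin{proof}
For a positive matrix $(b_{ij})$, let $B_i$ be the simplex with vertices $0$ and $b_{ij}$ times the $j$th basis vector, $j\le n$. We use that the mixed volume $\mathsf V$ is monotone, continuous and Minkowski linear in each argument (Schneider, 2014, Chapter 5). We claim that
\[
n!\,\mathsf V(B_1,\ldots,B_n)=\max_\tau\prod_ib_{i\tau(i)} .
\]
Scaling a row or a column multiplies both sides by the same factor. By assignment duality we may thus assume that $b_{ij}\le1$, with equality along a permutation $\tau$. Then $B_i$ contains the unit segment in direction $\tau(i)$ and lies in the standard simplex. Both bounds give $\mathsf V=1/n!$, proving the claim.

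Take $b_{ij}=\exp(tz_{ij})$. By independence and linearity, $\E\exp(tH)=n!\operatorname{vol}(\mathcal K)$, where $\mathcal K$ is the Minkowski mean of $B_1$. The set $\mathcal K$ consists of the points $(\E\{\pi_j\exp(tz_j)\})_j$ with random $\pi_j\ge0$ and $\sum_j\pi_j\le1$. Its support function at $x\in\R_+^n$ is $\E\max_jx_j\exp(tz_j)$, so its gauge is $\|\cdot\|_t$. This proves the integral formula.

Represent the boundary point $e/\|e\|_t$ by $(\pi_j)$, and let $x\ge0$ be an outer normal there. Then $(\pi_j)$ is a randomized maximizer of $x_j\exp(tz_j)$. Since $\E\pi_j>0$, every $x_j$ is positive, and we may write $x_j=\exp(-tr'_j)$ with $\E u_{r'}=0$. So the supremum is attained at $r'$, which is a potential of $e'=(\|e\|_t\E\pi_j)_j$. The gradient of $\|\cdot\|_t$, where it exists, is $x/\E\exp(tu_{r'})$. For any potential $r$, the ratio defining $\|e\|_t$ equals
\[
|e|-t\ip er+\frac{t^2}2\Big(\sum_je_jr_j^2-|e|\E u_r^2\Big)+O(|e|t^3L^3).
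\]
Evaluating it at a potential of $e$ gives the lower bound in (\ref{exp}). Evaluating it at $r'$ and using $\ip e{r'}\ge G(e)$ gives the upper bound. Differentiating the integral formula at $t=0$ gives the mean.
\end{proof}

Let $\varphi^0$, $r^0$ and $u^0=\max(Z-r^0)$ be the corresponding objects for $Z$, and let $J$ be the maximizing index. Define $\rho_n$ by $\bP(\rho_n)=\exp(-\gamma)/n$.

\begin{lemma}\label{iid}
Suppose $n^{-12}\le w_j\le50(\log n)/n$ for all $j$, and put $y_j=\log(nw_j)$. Then $0.8\beta\le r^0_j\le6\beta$, $w_j\asymp\bP(r_j^0)$, and
\[
\max_j\frac{|\beta(r_j^0-\rho_n)+y_j|}{1+y_j^2}\to0,\qquad \beta^2\E(u^0)^2\to\frac{\pi^2}6 .
\]
Moreover, the median of $u^0$ is $O(1/\beta)$, and $Z_J/\beta\to1$ in every moment.
\end{lemma}
\begin{proof}
Drop the superscript. Let $F(x)=\prod_j\Phi(x+r_j)$ be the distribution function of $u$, let $x_0$ be its median, and put $b_j=x_0+r_j$. Since $w_j\ge\bP(b_j)/2$, we have $b_j\ge0.9\beta$ and $\sum_j\bP(b_j)\to\log2$. The hazard rate $\Phi'/\bP$ is increasing and lies in $[x,x+1]$ at $x\ge0$. Therefore
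\[
1-F(x_0+x/\beta)\le\exp(-x/2)\quad(x\ge0),\qquad \log F(x_0-x/\beta)\le-\tfrac12\exp(x/2)\quad(0\le x\le\beta^2/3).
\]
As $\log F$ is concave, $\E\exp\{-b\beta(u-x_0)\}=O(1)$ for every fixed $b>0$. The same bounds hold for $u_{-j}$, the maximum without index $j$. Since $\E u=0$, it follows that $x_0=O(1/\beta)$.

Now $w_j=\E\bP(r_j+u_{-j})$. For $0\le r\le6\beta$ we have $\bP(r+x)\le\bP(r)\exp\{7\beta\max(-x,0)\}$. If $r_j>6\beta$, this gives $w_j=O\{\bP(6\beta)\}=O(n^{-36})$, which is excluded. Thus $r_j\le6\beta$ and $w_j\asymp\bP(r_j)$.

Call $j$ large if $w_j\ge1/(n\log n)$. For large $j$, $r_j/\beta\to1$ uniformly. The other indices have total weight at most $1/\log n$. Hence, for fixed $x$,
\[
-\log F(x/\beta)=\{1+o(1)\}\exp(-x)\sum_j\bP(r_j).
\]
The tail bounds and $\E u=0$ force $\beta u$ to converge, with all moments, to the centered Gumbel law. That law has variance $\pi^2/6$, and the mean of $\exp(-x)$ under it is $\exp(\gamma)$. So $w_j/\bP(r_j)\to\exp(\gamma)$ uniformly over large $j$.

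Consequently $\log\bP(\rho_n)-\log\bP(r_j)$ equals $-y_j+o(1)$ for large $j$ and $-y_j+O(1)$ otherwise. It also equals $r_j-\rho_n$ times an intermediate hazard rate, which is $\beta\{1+o(1)\}$ in the first case and of order $\beta$ in the second. In the second case $|y_j|\ge\log\log n$. This proves the first limit. Finally, $Z_J=u+r_J$, and $J$ is large with probability $1-o(1)$.
\end{proof}

\begin{lemma}\label{close}
Let $z$ be the clipped vector of a regular array, let $w$ be as in Lemma \ref{iid}, and let $r$ be any potential. Then
\[
\sum_jw_j(r_j-r_j^0)^2\lp\eta,\qquad \E u_r^2-\E(u^0)^2\lp\eta^{1/2}.
\]
\end{lemma}
\begin{proof}
Put $d=r-r^0=O(L)$. Lemma \ref{comp} gives $\varphi-\varphi^0\lp\eta$ everywhere. So $\varphi^0(-r)\lp\eta$ and, by (\ref{G}), $\ip wd\lp\eta$. The nonnegative variable $\Xi=\max(Z-r)-u^0+d_J$ therefore has mean $\lp\eta$.

Let $J'$ be the runner-up in $Z-r^0$ and $g$ its distance from the maximum. Then $\Xi\ge(d_J-d_{J'}-g)_+$. The joint density of $J=j$, $J'=j'$ and the two top values $x>x'$ is at least $\Phi'(x+r_j^0)\Phi'(x'+r^0_{j'})F(x')$. For $x,x'\in[x_0,x_0+2/\beta]$, this is at least a constant times $\beta^2w_jw_{j'}$ by Lemma \ref{iid}. Hence
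\[
\sum_{j,j'}w_jw_{j'}\,\beta\int_0^{1/\beta}(d_j-d_{j'}-g)_+\,dg\lp\eta .
\]
Since $d=O(L)$, this gives $\sum_{j,j'}w_jw_{j'}(d_j-d_{j'})^2\lp\eta$, and the first bound follows.

Next, $\E|\max(Z-r)-u^0|\le\E\Xi+\E|d_J|\lp\eta^{1/2}$. Both variables are $O(L)$ up to negligible tails. Lemma \ref{comp}, applied to a smoothly truncated square, compares $u_r$ with $\max(Z-r)$ and gives the second bound.
\end{proof}

\section{Technical details}\label{appB}
In this appendix the array is regular and $U$ has independent coordinates with densities as in Assumption \ref{a4}. Write its density as $\exp(-\Psi)$. For $i=1,2$, let
\[
\cG_i=\{x:\ \|x\|_\infty\le iL,\ |\ip{\nabla\Psi(x)}{a_j}|\le iL\text{ for all }j\}.
\]
The coordinates of $\nabla\Psi(U)$ are independent and centered with bounded moments, so $U\in\cG_1$ is overwhelming. Lemmas \ref{change}--\ref{taylor} do not use the bound on $|a_{jk}|$. They therefore apply also to $Z$, with an orthonormal array.

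\subsection{A change of variables}
Call $\xi(x)=\sum_j\lambda_j(x)a_j$ \emph{admissible} if $|\lambda_j|\le2$, at most $4L$ coefficients are nonzero at each $x$, and $\lambda$ is Lipschitz from $\ell^2$ to $\ell^1$ with constant $\lp1$.

\begin{lemma}\label{change}
Let $\xi$ be admissible and $T_t(x)=x+t\xi(x)$. For $|t|\le L^{-C}$ with $C$ large, $T_t$ is a bi-Lipschitz bijection, $T_t(\cG_2)\supset\cG_1$, and
\[
\mathcal J_t=\exp(\Psi-\Psi\circ T_t)\det\nabla T_t
\]
satisfies $\partial_t^r\mathcal J_t\lp1$ almost everywhere on $\cG_2$, for $0\le r\le l+1$. Up to a negligible term, the squared Hellinger distance between $U$ and $T_t(U)$ is $\lp t^2$.
\end{lemma}
\begin{proof}
Both $\|\xi\|$ and its Lipschitz constant are $\lp1$, so $T_t$ is a bi-Lipschitz bijection. Within unit distance of $\cG_2$, the derivatives of each $\psi$ are $\lp1$. So $\ip{\nabla\Psi}{a_j}$ has gradient $\lp1$ there, which gives the inclusion. The first $t$-derivative of $\Psi\circ T_t$ is $\sum_j\lambda_j\ip{\nabla\Psi\circ T_t}{a_j}\lp1$, and the $r$th is $\lp\|\xi\|^r$ for $r\ge2$. Almost everywhere, $\nabla\xi$ has rank at most $4L$ and norm $\lp1$. Thus the determinant is a product of at most $4L$ factors $1+t\theta$ with $\theta\lp1$. This proves the derivative bounds.

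Finally, $\mathcal J_t$ is the density of $T_t^{-1}(U)$ relative to $U$. It satisfies $\mathcal J_t-1\lp|t|$ on $\cG_2$, and both laws give the complement of $\cG_2$ negligible mass. Hellinger distance is invariant under the bijection $T_t$.
\end{proof}

\subsection{Few indices are nearly maximal}
Fix $v\in\R^N$. Define the gaps $g_j(x)=\max_i(\ip x{a_i}+v_i)-\ip x{a_j}-v_j$, and let $g_*$ be the $2\lceil L\rceil$th smallest of them.

\begin{lemma}\label{few}
For $\omega=L^{-C}$ with $C$ large, the event $g_*(U)>5\omega$ is overwhelming. Also, up to a negligible term, $\pr\{g_j(U)\le5\omega\}\le3\pr(j\text{ is the only maximizer})$.
\end{lemma}
\begin{proof}
Let $I$ be a set of $k\le\lceil L\rceil$ indices. Suppose $x\in\cG_1$ and $g_j(x)\le5\omega$ for all $j\in I$. Translate $x$ by $6\omega\sum_{j\in I}a_j$. Since $12k\delta<1$, the indices in $I$ become strictly the top $k$. For $C$ large, $\Psi$ changes by at most one. Hence
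\[
\pr\{U\in\cG_1,\ g_j(U)\le5\omega\text{ for all }j\in I\}\le3\pr(I\text{ is strictly the top }k).
\]
The case $k=1$ is the second claim. For $k=\lceil L\rceil$, sum over $I$. The events on the right are disjoint, so $\pr\{U\in\cG_1,\,g_*(U)\le5\omega\}\le3/\binom{2k}k$, which is negligible.
\end{proof}

\subsection{Taylor expansion of the expected maximum}
\begin{lemma}\label{taylor}
For $v\in\R^N$ and $\|h\|_\infty\le1$, there is a polynomial $\Pi$ of degree at most $l$, with nonconstant coefficients $\lp1$, such that
\[
\varphi(v+th)-\Pi(t)\lp|t|^{l+1}+\nu\qquad\text{for all }t\in\R,
\]
where $\nu$ is negligible. For $\varphi^0$, the coefficient of $t^l$ is $\nabla^l\varphi^0(v)[h^{\otimes l}]/l!+O(1/p)$.
\end{lemma}
\begin{proof}
Assume $\max v=0$. We move $x$ so as to undo the perturbation $th$ on the nearly maximal indices. Let $\chi$ equal one on $(-\infty,1]$ and zero on $[2,\infty)$, and be linear in between. Let $\Lambda(x)$ be the diagonal matrix with entries
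\[
\chi(g_j/\omega)\,[1-\chi\{g_*/(2\omega)\}].
\]
Fewer than $2\lceil L\rceil$ entries are nonzero, and each is Lipschitz with constant $O(1/\omega)$. Let $\Theta$ be the Gram matrix of the array minus the identity, and define $\lambda(x)$ by $\lambda=-\Lambda(h+\Theta\lambda)$. The matrix $\Lambda\Theta$ has norm at most $2\lceil L\rceil\delta\le1/2$ on $\ell^1$ and on the relevant coordinates of $\ell^\infty$. So the solution is unique and $\xi=\sum_j\lambda_ja_j$ is admissible. We have $|\ip\xi{a_j}|\le3$ for all $j$, and $\ip\xi{a_j}=-h_j$ wherever $\Lambda_{jj}=1$.

Let $\cG=\cG_2\cap\{g_*\ge4\omega\}$ and $|t|\le L^{-C}$, with $C$ large. For $x\in\cG$, compare $\ip{T_tx}{a_j}+v_j+th_j$ with $\ip x{a_j}+v_j$. They are equal if $g_j(x)\le\omega$, and otherwise differ by at most $4|t|<\omega$. So their maxima over $j$ are equal. Moreover $T_t(\cG)$ contains $\cG_1\cap\{g_*>5\omega\}$, which is overwhelming by Lemma \ref{few}. Changing variables gives, up to a negligible term,
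\[
\varphi(v+th)=\E\{\max(z+v)\,\mathcal J_t(U);\,U\in\cG\}.
\]
Let $\Pi$ be the Taylor polynomial of the right side, and apply Lemma \ref{change}. For $|t|>L^{-C}$ the bound is trivial, since $\varphi(v+th)\lp1+|t|$.

The function $\varphi^0(v+th)$ is smooth, and each derivative is bounded by a power of $n$. Comparing its Taylor polynomial with $\Pi$ on $|t|\le p^{-b}$, for $b$ large, proves the last claim.
\end{proof}

\subsection{Changing the law of a row}
Let $\varphi_P$ and $\varphi_Q$ correspond to the laws of $U_1$ and $V_1$, and put $a_{\cdot k}=(a_{jk})_j$.

\begin{lemma}\label{swap}
Under Assumption \ref{a4}, $\varphi_Q-\varphi_P\lp p^{1-l/2}$ everywhere. Let $w$ be as in Lemma \ref{iid}, and let $r$ be a potential for either law or for a mixture of them. Then
\[
(\varphi_Q-\varphi_P)(-r)=\frac1{l!}\sum_k\Delta_k\nabla^l\varphi^0(-r^0)[a_{\cdot k}^{\otimes l}]+O(p^{1-l/2-c}).
\]
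\end{lemma}
\begin{proof}
Exchange the coordinates one at a time. At step $k$, let $\varphi_k$ be the expected maximum for the hybrid vector with coordinate $k$ deleted. Giving that coordinate the value $x$ changes $\varphi_k(v)$ into $\varphi_k(v+x\delta h)$, where $h=a_{\cdot k}/\delta$. Apply Lemma \ref{taylor}, and let $\theta_k$ be the coefficient of $t^l$. The terms of lower degree cancel, so
\[
\varphi_Q(v)-\varphi_P(v)-\delta^l\sum_k\Delta_k\theta_k\lp q\delta^{l+1}.
\]
This proves the first claim.

To identify $\theta_k$ at $v=-r$, let $\varphi$ belong to the law for which $r$ is a potential, put $d=r-r^0$, and let $\|h'\|_\infty\le\omega$. By Lemma \ref{few}, the maximizer of $Z-r^0+h'$ equals $j$ with probability at most $3w_j$, up to a negligible term. The same holds for the maximizer of $z-r+h'$. Evaluate each competing maximum at these indices. Since $\sum_jw_j|d_j|\lp\eta^{1/2}$ by Lemma \ref{close}, we get
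\[
\varphi^0(-r+h')\ge\varphi^0(-r^0+h')-L^C\eta^{1/2},\qquad \varphi(-r^0+h')\ge\varphi(-r+h')-L^C\eta^{1/2}.
\]
By Lemma \ref{comp}, both $\varphi-\varphi^0$ and $\varphi_k-\varphi^0$ are $\lp\eta$. Hence $\varphi_k(-r+h')-\varphi^0(-r^0+h')\lp\eta^{1/2}$.

Put $t_0=\eta^{1/(2l+2)}$. The polynomials of Lemma \ref{taylor} for $\varphi_k$ at $-r$ and for $\varphi^0$ at $-r^0$ then differ by $\lp t_0^{l+1}$ on $[-t_0,t_0]$. Their coefficients of $t^l$ therefore differ by $\lp t_0$, which proves the second claim.
\end{proof}

\section{Proofs of the theorems}
Let $\mathcal I=[n^{-10},20\log n]$. Call $e\in\mathcal I^n$ \emph{typical} if the averages of $e_j$, $e_j^2$, $e_j\log e_j$ and $e_j\log^2e_j$ are within $n^{-1/4}$ of their standard exponential means. Exponential weights are typical with probability $1-O(n^{-9})$. Conditioned on $\mathcal I^n$, they are typical with probability at least $1-\exp(-n^{1/3})$, by Hoeffding's inequality.

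\begin{proof}[Proof of Theorem \ref{th1}]
Clip the entries $\ip{U_i}{a_j}$ and subtract $\rho_n$ from each. Let $H$ be the resulting assignment value. It suffices to treat $H$ in place of $M_n/s-n\rho_n$. In this proof $G$, $r$ and $r^0$ refer to the shifted entries.

\textbf{Step 1: a CLT given the array.} Fix a sequence of regular arrays and $\theta>0$, and put $t=\theta\beta/n^{1/2}$. Let $e$ be typical and $e'_j/e_j=\exp\{O(tL)\}$. The normalized weights of $e'$ satisfy $n\sum_jw_j^2\le3$, and hence $\sum_jw_j(1+y_j^2)^2=O(1)$. By Lemmas \ref{iid} and \ref{close}, any potential $r$ of $e'$ satisfies
\begin{equation}\label{pot}
\frac1n\sum_je_j(\beta r_j+\log e_j)^2\to0,\qquad\beta^2\E u_r^2\to\frac{\pi^2}6 .
\end{equation}
Since $\E_e(e_1\log^2e_1)=\gamma^2-2\gamma+\pi^2/6$, expansion (\ref{exp}) becomes
\begin{equation}\label{lap}
|e|-\|e\|_t=tG(e)+\theta^2(2\gamma-\gamma^2)/2+o(1)
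\end{equation}
for typical $e$. On all of $\mathcal I^n$ it holds with an error $\lp1$.

The partial derivatives of $\|e\|_t$ lie in $[1/2,2]$. Under the density proportional to $\exp(-\|e\|_t)$, each coordinate therefore has conditional density at most $2\exp(-x/2)$. So restricting the integral in Lemma \ref{vol} to $\mathcal I^n$ changes it by a factor $1+O(n^{-9})$. Writing $\E'$ for exponential weights conditioned on $\mathcal I^n$, we obtain
\[
\E\{\exp(tH)\mid a\}=\{1+o(1)\}\E'\exp(|e|-\|e\|_t),\qquad \E(H\mid a)=\E'G+o(1).
\]

Let $f(x)=x-x\log x$ and $\mathcal R(e)=G(e)-\beta^{-1}\sum_jf(e_j)$. By (\ref{pot}), the quantity $t^2\sum_je_j(\partial_j\mathcal R)^2$ is $o(1)$ for typical $e$, and it is $\lp1$ on $\mathcal I^n$. Under $\E'$, each $(2e_j)^{1/2}$ is more log-concave than a standard Gaussian, so it is a $1$-Lipschitz image of one. For Lipschitz $F$, Pisier (1986, Theorem 2.2) gives $\E\exp\{F(Z)-\E F(Z)\}\le\E\exp\{\pi^2\|\nabla F(Z)\|^2/8\}$. Hence, for every fixed real $b$,
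\[
1\le\E'\exp\{bt(\mathcal R-\E'\mathcal R)\}\le\E'\exp\Big\{\frac{\pi^2}4b^2t^2\sum_je_j(\partial_j\mathcal R)^2\Big\}\to1 .
\]
Here the atypical weights contribute at most $\exp(L^C-n^{1/3})$. Thus $t(\mathcal R-\E'\mathcal R)\to0$ in probability, with all exponential moments bounded.

The centered sum $n^{-1/2}\sum_j\{f(e_j)-\E'f(e_j)\}$ has independent terms, and its moment generating function converges to that of a normal law. The first two derivatives of the gamma function at $2$ and $3$ give its variance as $\gamma^2-2\gamma-2+\pi^2/3$. Combine these facts with (\ref{lap}), bounding the atypical part by the Cauchy--Schwarz inequality. We get
\[
\E\big[\exp\{t(H-\E(H\mid a))\}\mid a\big]\to\exp(\kappa\theta^2/2)\qquad\text{for every }\theta>0 .
\]
Convergence of moment generating functions on an open interval, even one not containing zero, implies weak convergence (Mukherjea et al., 2006). So, given the array, $\beta n^{-1/2}\{H-\E(H\mid a)\}\to N(0,\kappa)$.

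\textbf{Step 2: the conditional mean is concentrated.} By Lemma \ref{vol}, $\E(H\mid a)=\E_eG$. Replace $a_1$ by an independent copy, and let $\tilde r$ be the new potential. The two versions of $G$ agree at $e_1=0$. Also $\E_e\int_0^{e_1}g(x)\,d x=\E_eg(e_1)$ for bounded $g$. So $\E_eG$ changes by $\E_e(r_1-\tilde r_1)$. The Efron--Stein inequality and exchangeability give
\[
\var\{\E(H\mid a)\}\le C\,\E\Big\{\sum_j(r_j-r_j^0)^2;\ e\text{ typical},\ a\text{ regular}\Big\}+o(1).
\]
By Lemma \ref{close}, the indices with $e_j\ge\eta^{1/2}$ contribute $\lp n\eta^{1/2}$. So do the others, because their expected number is at most $n\eta^{1/2}$. The variance is thus $o(n/\beta^2)$, and the CLT follows.

\textbf{Step 3: the mean.} For typical $e$, (\ref{pot}) gives $G(e)=\ip er=-n\{1-\gamma+o(1)\}/\beta$. Since $\rho_n=\Phi^{-1}(1-1/n)+\{\gamma+o(1)\}/\beta$, the expansion of $\E M_n$ follows.
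\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Center both laws and put $P_x=(1-x)P+xQ$ for $x\in[0,1]$. Fix a regular array. Let $G_x$ be the function (\ref{G}) for rows drawn from $P_x$, and let $r^{(x)}$ be a potential. Since $\varphi$ is linear in the law of the row, (\ref{G}) gives
\[
x|e|(\varphi_Q-\varphi_P)(-r^{(x)})\le G_x(e)-G_0(e)\le x|e|(\varphi_Q-\varphi_P)(-r^{(0)}).
\]
Apply the second part of Lemma \ref{swap} for typical $e$ and the first part otherwise. Then average over $e$ and over columns drawn from $P_y$. By Lemma \ref{vol},
\begin{gather*}
m(P_x,P_y)-m(P,P_y)=xB(y)+O(nsp^{1-l/2-c}),\\
B(y)=\frac s{l!}\sum_k\Delta_k\E\big\{|e|\,\nabla^l\varphi^0(-r^0)[a_{\cdot k}^{\otimes l}];\ e\text{ typical}\big\}.
\end{gather*}
Irregular arrays contribute a negligible amount.

The vector $r^0$ depends only on $e$, and the entries of $a_{\cdot k}$ are independent. Their moments of order below $l$ do not depend on $y$. Their $l$th moment increases with $y$ at the rate $s^{-l}\sum_{k'}A_{kk'}^l\Delta_{k'}$. So only the diagonal of $\nabla^l\varphi^0$ contributes to $B(y)-B(0)$. By (\ref{tensor}), $B(y)=B(0)+yB_1$, where
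\[
B_1=\frac{s^{1-l}}{l!}\|\cT_1-\cT_2\|_{\rm F}^2\ \E\Big\{|e|\sum_j\partial_j^l\varphi^0(-r^0);\ e\text{ typical}\Big\}.
\]
Now $\partial_j\varphi^0(v)=\int\Phi'(x-v_j)\prod_{i\ne j}\Phi(x-v_i)\,dx$. Differentiating $l-1$ more times in $v_j$ gives
\[
\sum_j\partial_j^l\varphi^0(-r^0)=\E\,\mathrm{He}_{l-1}(Z_J),
\]
where $\mathrm{He}_{l-1}$ is the monic Hermite polynomial. By Lemma \ref{iid}, this is $\beta^{l-1}\{1+o(1)\}$. Using the symmetry of $m$, we arrive at
\begin{equation}\label{bil}
m(P_x,P_y)=m(P,P)+(x+y)B(0)+xyB_1+O(nsp^{1-l/2-c}).
\end{equation}
Hence $\mathcal C_n=B_1+O(nsp^{1-l/2-c})$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
The terms defining $\hat\sigma_n^2$ are independent, with mean $4s^2$ and variance $O(s^4)$. So $\hat\sigma_n/\sigma_n\to1$ in probability. In (\ref{dec}), the last two terms have variance $O(p)=o(\sigma_n^2)$. The linear term has variance $O(n\|\mu_1-\mu_2\|^2)$, so it is $o_p(\sigma_n+n\|\mu_1-\mu_2\|^2)$.

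In cases (i) and (ii), the four assignment values in $S_n$ are independent and have the same $\sigma_n$. Theorem \ref{th1} shows that their contribution to $(S_n-\E S_n)/(4\sigma_n)$ is asymptotically standard normal. By (\ref{meanS}) and Theorem \ref{th2}, $\E S_n/(4\sigma_n)=\lambda_n\{1+o(1)\}$, and it is zero under $H_0$. This proves (i) and (ii).

For (iii), put $b_i=\|\Sigma_i\|_{\rm F}$. Theorem \ref{th1} gives $\mathcal C_n=n\beta\{b_1+b_2-2s+o(p^{1/2})\}$. Also
\[
(b_1+b_2)^2-4s^2=2\|\Sigma_1-\Sigma_2\|_{\rm F}^2-(b_1-b_2)^2\ge\|\Sigma_1-\Sigma_2\|_{\rm F}^2 .
\]
So $\mathcal C_n\asymp n\beta p^{1/2}$, which dominates all the fluctuations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Take $\mu_1=\mu_2=0$. Let $H_0^*=M_n/s$, and let $H_1^*,H_2^*,\ldots$ be its values at independent uniform splits. The sum of the squared norms is the same for all splits, so
\[
\E\hat\pi_n^B=\pr(H_b^*\le H_0^*\text{ for }b=1,\ldots,B).
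\]
As a function of one observation, each $H_b^*$ has the form $\max(z+v)$. The array consists of the points on the opposite side of the split, and $v$ is determined by the other observations.

(i) In a random split, each side contains $n/2+O_p(n^{1/2})$ points from $P$. The same is true of two independent samples from $P_{1/2}$. Couple the two configurations so that they share all but $k=O_p(n^{1/2})$ points. Given the counts and the shared points, each clipped assignment value has standard deviation $O(Lk^{1/2})$, by bounded differences. By Lemma \ref{swap}, applied to one point at a time, their conditional means differ by $\lp kp^{1-l/2}$ with probability tending to one. Theorem \ref{th1} and (\ref{bil}) now give
\[
s(H_1^*-H_0^*)=m(P_{1/2},P_{1/2})-m(P,Q)+O_p(\sigma_n)=\{1+o(1)\}B_1/4+O_p(\sigma_n).
\]
The hypothesis implies $B_1/\sigma_n\to\infty$, so $\E\hat\pi_n\to0$.

(ii) Fix $B$ and put $h_n=n^{1/2}p^{-c_1}$, with $c_1>0$ small. Let $f:\R^{B+1}\to\R$ be bounded with three bounded derivatives. In $\E f(H_0^*/h_n,\ldots,H_B^*/h_n)$, replace the $n$ points from $Q$ by points from $P$, one at a time. At each step, write $H_b^*=\max v^{(b)}+\zeta_b$, where $|\zeta_b|\le\|z\|_\infty$, and expand in the $\zeta_b$. The exchange alters $\E\zeta_b$ by $\lp p^{1-l/2}$, by Lemma \ref{swap}. It alters $\E\zeta_b\zeta_{b'}$ by $\lp\eta$, by Lemma \ref{comp}. The total change is
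\[
\lp n\big(p^{1-l/2}h_n^{-1}+\eta h_n^{-2}+h_n^{-3}\big),
\]
which tends to zero for small $c_1$. When all points come from $P$, the $H_b^*$ are exchangeable. We show below that in this case
\begin{equation}\label{anti}
\pr(|H_0^*-H_1^*|\le h_n)\to0 .
\end{equation}
Approximating the indicator of $\{H_0^*\ge\max_bH_b^*\}$ from both sides at scale $h_n$ then gives $\E\hat\pi_n^B\to1/(B+1)$. These are the moments of the uniform law.

We prove (\ref{anti}) by a perturbative coupling in the manner of Chatterjee (2019). Among the points on the first side of split $1$, let $I$ index those on the first side of split $0$, and $I'$ the rest. Pairs in $I\times I'$ are available in split $0$ but not in split $1$. Pairs within $I$ are available in neither.

Choose $c_2>0$ with $n^{7c_2}\le L$; it may depend on $\varepsilon$. Let $\chi_1$ increase linearly from zero at $(1-2c_2)\beta$ to one at $(1-c_2)\beta$. Let $\chi_2$ decrease linearly from one at $(1-3c_2)\beta$ to zero at $(1-2c_2)\beta$. Both are constant outside these ranges. Let $z_*(x)$ be the $\lceil L\rceil$th largest of $\ip x{a_j}$, $j\in I'$. The field
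\[
\xi(x)=\chi_2\{z_*(x)\}\sum_{j\in I'}\chi_1(\ip x{a_j})\,a_j
\]
is admissible. Replace $U_i$ by $U_i+t\xi(U_i)$ for all $i\in I$. By Lemma \ref{change}, this changes the law of the data by $o(1)$ in total variation, uniformly over $0\le t\le t_1=n^{-1/2}L^{-C}$.

As a function of $t$, $H_1^*$ has Lipschitz constant $\lp n\delta$, while $H_0^*$ is convex. We bound the slope of $H_0^*$ at zero using the optimal matching of split $0$. Three facts are needed.

First, split $1$ is independent of this matching, so $\{1/4+o_p(1)\}n$ matched pairs lie in $I\times I'$. Second, the matched entries have average $\beta\{1+o_p(1)\}$ by Theorem \ref{th1}, while $\E(\max z-\beta)_+=o(\beta)$ by Lemma \ref{comp}. So all but $o_p(n)$ of them exceed $(1-c_2)\beta$. Third, after truncating the coordinates at $L$, Bernstein's inequality bounds the expected number of entries above $(1-3c_2)\beta$ in a row by $n^{6c_2+o(1)}=o(L)$. So the factor $\chi_2$ equals one for all but $o_p(n)$ rows.

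With probability tending to one, $H_0^*-H_1^*$ therefore increases at rate at least $n/5$ for $t\ge0$. On that event, it lies in $[-h_n,h_n]$ for a set of $t$ of length at most $10h_n/n$. Averaging over $t\in[0,t_1]$ bounds the probability in (\ref{anti}) by $o(1)+10h_n/(nt_1)$, which tends to zero.
\end{proof}
\end{appendices}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Chatterjee, S. (2006). A generalization of the Lindeberg principle. \emph{Ann. Probab.} 34, 2061--2076.

Chatterjee, S. (2019). A general method for lower bounds on fluctuations of random variables. \emph{Ann. Probab.} 47, 2140--2171.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. \emph{Ann. Statist.} 41, 2786--2819.

del Barrio, E., Gonz\'alez-Sanz, A., Loubes, J.-M. and Rodr\'iguez-V\'itores, D. (2025). Distributional limit theory for optimal transport. arXiv:2505.19104.

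del Barrio, E. and Loubes, J.-M. (2019). Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47, 926--951.

Feng, K., Hong, H., Li, J. and Wei, W. (2026). Optimal allocation and volume under surface. arXiv:2609.38875.

Feng, S. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.

Feng, S. and Mordant, G. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.

Gao, H. and Shao, X. (2023). Two sample testing in high dimension via maximum mean discrepancy. \emph{J. Mach. Learn. Res.} 24.

Ghosh, A., Sherkar, V., Banerjee, B. and Ghosh, A. K. (2026). High-dimensional two-sample testing: from optimal transport to optimal derangements. arXiv:2610.38519.

Gretton, A., Borgwardt, K. M., Rasch, M. J., Sch\"olkopf, B. and Smola, A. (2012). A kernel two-sample test. \emph{J. Mach. Learn. Res.} 13, 723--773.

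Hu, X. and Lin, Z. (2026). Neural Wasserstein two-sample tests. arXiv:2601.21732.

Mordant, G. (2026). A central limit theorem for the random assignment problem. arXiv:2608.05123.

Mordant, G. and Segers, J. (2021). Maxima and near-maxima of a Gaussian random assignment field. \emph{Statist. Probab. Lett.} 173, 109087.

Mukherjea, A., Rao, M. and Suen, S. (2006). A note on moment generating functions. \emph{Statist. Probab. Lett.} 76, 1185--1189.

Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, 167--241. Springer.

Ramdas, A., Garc\'ia Trillos, N. and Cuturi, M. (2017). On Wasserstein two-sample testing and related families of nonparametric tests. \emph{Entropy} 19, 47.

Schneider, R. (2014). \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press.

Sz\'ekely, G. J. and Rizzo, M. L. (2004). Testing for equal distributions in high dimension. \emph{InterStat} 5.

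Vitale, R. A. (1991). Expected absolute random determinants and zonoids. \emph{Ann. Appl. Probab.} 1, 293--300.

Whittle, P. (1960). Bounds for the moments of linear and quadratic forms in independent variables. \emph{Theory Probab. Appl.} 5, 302--305.

Yan, J. and Zhang, X. (2023). Kernel two-sample tests in high dimensions: interplay between moment discrepancy and dimension-and-sample orders. \emph{Biometrika} 110, 411--430. arXiv:2201.00073.

Zhu, C. and Shao, X. (2021). Interpoint distance based two sample tests in high dimension. \emph{Bernoulli} 27, 1189--1211.
\endgroup

\end{document}
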